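\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mB}{\mathbb{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf{1}}

\title{\bf The Radon transform of convex bodies and the problems of
Barker--Larman and Hammer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
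In \cite{clss}, the Radon transform and its dual are used together to move
between functions on a Euclidean space and functions on its planar slices. We
study the Radon transform of indicator functions of convex bodies and answer two
uniqueness questions in the negative. First, in dimensions $2$ and $4$ there are
different convex bodies, containing a ball in their interiors, whose sections by
every hyperplane tangent to the ball have equal volumes. This disproves the
conjecture of Barker and Larman. Second, for any two points of $\mR^n$,
$n\geq2$, there are different convex bodies with equal directed X-rays at both
points. Both results come from one existence theorem for thin planar regions
with vanishing weighted Radon transform.
\end{abstract}

\section{Introduction}

A basic question of geometric tomography (see \cite{gardner}) is how much of the
Radon transform of a convex body is needed to identify the body. We consider two
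classical instances of it.

Barker and Larman \cite{bl} asked whether a convex body containing a ball in its
interior is determined by the volumes of its sections by the hyperplanes tangent
to the ball. In the plane this is so if one of the competing bodies is a
concentric disc (\cite{santalo,bl}). It is also true within the class of
polytopes (\cite{yaskin}), and there are planar uniqueness theorems which use
two discs instead of one (\cite{yz}). Recent work on the problem includes a
study of bodies whose tangent sections have constant volume (\cite{hr}) and an
approximate counterexample in dimension $4$ (\cite{haddad}). To our knowledge,
the question has remained open in every dimension, the plane included.

Hammer \cite{hammer} asked how many X-rays from point sources determine a planar
convex body. Falconer \cite{falconer} and Gardner \cite{gardner83} proved that
directed X-rays at two points suffice if the line through the points meets the
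interior of the body. Vol\v ci\v c \cite{volcic} proved that directed X-rays at
three noncollinear points always suffice. As far as we know, it has not been
decided whether two points always suffice; see \cite[Chapter 5]{gardner} for an
account.

The aim of this paper is to show that uniqueness fails in both problems. The
Radon transform and its dual also appear in the paper \cite{clss} of Colombo, L\'avi\v cka, Sabadini and
Sou\v cek on monogenic functions. There the Radon transform turns a problem in
many variables into a problem on planar slices. The kernel of the dual transform
is split off, and the inversion is done on homogeneous building blocks and then
extended to a complete function space. Planar slices and a dual transform appear here too, although no
monogenic functions occur. Each of our problems becomes an equation for a cyclic
chain of planar lenses. The kernel of the corresponding dual transform is
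one-dimensional, and we prove that it is the only obstruction to solving the
linearized equation.

Our equation is nonlinear, and we use estimates, whereas \cite{clss} has explicit
multipliers. Moving one boundary arc of a lens transports an error in the
transform from one family of lines to the next. Two adjacent thin lenses
transport it along two different vector fields, and we arrange that these
generate locally the affine group of the line. A dilation by $J$ multiplies the
homogeneous part of degree $k$ of a density by $J^{-k-1}$. Hence, after
stretching an error and folding it back, almost nothing remains except its
integral. The integral is the pairing with the kernel of the dual transform, and
it vanishes.

Several ingredients are borrowed. Chains of components of $K\triangle L$ are a
standard tool in the subject
(\cite{gm,falconer,gardner83,volcic}). Reductions of even-dimensional bodies of
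revolution to planar equations were used for other section problems in
\cite{nrz}. The estimate for the stretching operator is of Lasota--Yorke type
(\cite{ly}), and the nonlinear step is the Nash--Moser iteration in a form close
to that of \cite{sr}.

The paper is arranged as follows. Section 2 contains the statements of Theorems
A and B. Section 3 provides the function spaces and the iteration. In Section 4
we study the Radon transform of a chain of lenses and prove the existence
theorem. Theorems A and B are deduced from it in Sections 5 and 6.

\section{Main results}

A convex body is a compact convex set with nonempty interior. We write $\mB$ for
the closed unit ball of $\mR^n$. The Radon transform of a function $F$ at a
hyperplane $H$ is $R[F](H)=\int_HF$, so that
$R[\one_K](H)=\vol_{n-1}(K\cap H)$.

\begin{thmA}
Let $n=2$ or $n=4$, and let $r>1$. Arbitrarily close to $r\mB$ in the Hausdorff
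metric there are convex bodies $K\neq L$ in $\mR^n$, containing $\mB$ in their
interiors, such that
$$\vol_{n-1}(K\cap H)=\vol_{n-1}(L\cap H)$$
for every hyperplane $H$ tangent to $\mB$. For $n=2$ they can be chosen
origin-symmetric.
\end{thmA}

\begin{remark}{\rm
The proof is in Section \ref{s-A}. The bodies we construct are not smooth and
neither is a ball. We do not settle the dimensions $n=3$ and $n\geq5$, nor the
special case of the problem in which one body is a ball.}
\end{remark}

\begin{definition}
The directed X-ray of a convex body $K$ at a point $p$ is the function which
assigns to each ray issuing from $p$ the length of its intersection with $K$.
\end{definition}

\begin{thmB}
Let $n\geq2$ and let $p_1,p_2$ be distinct points of $\mR^n$. There are convex
bodies $K\neq L$ in $\mR^n$, disjoint from the line through $p_1$ and $p_2$,
which have equal directed X-rays at $p_1$ and at $p_2$.
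\end{thmB}

\begin{remark}{\rm
The proof is in Section \ref{s-B}. Together with the theorem of Vol\v ci\v c,
Theorem B shows that the least number of sources whose directed X-rays determine
all planar convex bodies is three.}
\end{remark}

\section{Function spaces}

\subsection{Tame estimates}

Let $I=[0,1]$ and $\|a\|_k=\max_{j\leq k}\sup_I|a^{(j)}|$. The norm of a tuple is
the maximum of the norms of its entries. Put
$$E=\{a\in C^\infty(I):\ a(0)=a(1)=0\},$$
and let $\cD$ be the group of increasing $C^\infty$ diffeomorphisms of $I$. For
$c\in\cD$, the push-forward $c_*a=(a/c')\circ c^{-1}$ preserves $E$ and
integrals, and $(c\circ d)_*=c_*d_*$.

We use the following standard inequalities (see \cite[Part II, \S2.2]{hamilton}).
For $k\geq1$, and for $c\in\cD$ with $c'$ and $1/c'$ below a fixed bound,
\begin{equation}\label{e-moser}
\begin{gathered}
\|ab\|_k\leq C_k(\|a\|_k\|b\|_0+\|a\|_0\|b\|_k),\qquad
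\|c^{-1}\|_k\leq C_k\|c\|_k,\\
\|a\circ c\|_k\leq C_k(\|a\|_k+\|c\|_k\|a\|_1),\qquad
\|w(\cdot,c(\cdot))\|_k\leq C_k\|c\|_k,
\end{gathered}
\end{equation}
where $w$ is a fixed smooth function on $I^2$. We also use the interpolation
inequality $\|a\|_j^{k-i}\leq C_k\|a\|_i^{k-j}\|a\|_k^{j-i}$ for $i\leq j\leq k$.
It implies
\begin{equation}\label{e-interp}
\|a\|_{i+k-j}\|b\|_j\leq C_{i,k}(\|a\|_{i+k}\|b\|_0+\|a\|_i\|b\|_k),
\qquad0\leq j\leq k.
\end{equation}
Since $c_*a$ is the derivative of $(\int_0^{\,\cdot}a)\circ c^{-1}$, we have
\begin{equation}\label{e-push}
\|c_*a\|_k\leq C_k(\|a\|_k+\|c\|_{k+1}\|a\|_0).
\end{equation}
We denote by $\exp(tv)\in\cD$ the flow of the vector field $v\partial_y$,
$v\in E$.

\begin{lemma}\label{l-iter}
Fix $C_0,T>0$. Let $V\in E$, $\|V\|_1\leq C_0$, $0<\eps\leq1/(2C_0)$, and
$A=\id+\eps V$. If $m\in\mZ$ and $|m|\eps\leq T$, then $(A^m)'$ and $1/(A^m)'$
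are bounded and
$$\|A^m\|_k\leq C_k(1+\|V\|_k),$$
with constants depending only on $C_0,T,k$. If $\eps\to0$, $m\eps\to t$ and
$V\to v\in E$ uniformly, with $\|V\|_3$ bounded, then $A^m\to\exp(tv)$ in $C^2$.
\end{lemma}

\begin{proof}
As $A^{-1}=\id-\eps V\circ A^{-1}$ is of the same form, we may assume $m\geq0$.
The derivative $(A^m)'$ lies between $(1-\eps C_0)^m$ and $(1+\eps C_0)^m$. From
$A^{m+1}=A^m+\eps V\circ A^m$ and \eqref{e-moser} we get
$$\|A^{m+1}\|_k\leq(1+\eps C_k)\|A^m\|_k+\eps C_k\|V\|_k,$$
and the estimate follows by induction on $m$. Uniform convergence is the
convergence of Euler's method. The bound in $C^3$ and interpolation improve it
to convergence in $C^2$.
\end{proof}

\subsection{The Nash--Moser iteration}

There are linear operators $\Pi_t:E\to E$, $t\geq1$, such that for $j\leq k$
\begin{equation}\label{e-smooth}
\|\Pi_ta\|_k\leq C_kt^{k-j}\|a\|_j,\qquad
\|a-\Pi_ta\|_j\leq C_kt^{j-k}\|a\|_k.
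\end{equation}
Indeed, apply the usual smoothing operators on $C^\infty(I)$ and subtract the
affine function with the same values at $0$ and $1$. We need to know on what the
constants in the iteration depend, so we include the proof.

\begin{lemma}\label{l-NM}
Let $F$ be a finite product of copies of $E$, let $G$ be a subspace of such a
product, and let $0<\delta\leq1$. Let $\Phi:\{u\in F:\|u\|_4<\delta\}\to G$ be
twice continuously differentiable along segments. Suppose that each $\Phi'(u)$
has a right inverse $\Psi(u):G\to F$, and that for all $k\geq1$
\begin{gather}
\|\Phi(u)\|_k\leq C_k(1+\|u\|_{k+1}),\label{e-N1}\\
\|\Phi'(u)h\|_1\leq C\|h\|_3,\qquad
\|\Phi''(u)(h,h)\|_1\leq C\|h\|_3^2,\label{e-N2}\\
\|\Psi(u)D\|_k\leq C_k\big(\|D\|_k+(1+\|u\|_{k+2})\|D\|_1\big).\label{e-N3}
\end{gather}
If $\|\Phi(0)\|_1$ is below a positive threshold depending only on $\delta$ and
on these constants, then $\Phi(u)=0$ for some $u\in F$ with $\|u\|_4<\delta$.
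\end{lemma}

\begin{proof}
Let $t_0$ be large, $t_{m+1}=t_m^{3/2}$, and assume
$\|\Phi(0)\|_1\leq t_0^{-10}$. Define
$$u_0=0,\qquad h_m=-\Psi(u_m)\Phi(u_m),\qquad u_{m+1}=u_m+\Pi_{t_m}h_m.$$
Put $a_m=\|\Phi(u_m)\|_1$ and $b_{m,k}=1+\|u_m\|_{k+2}$. We show by induction
that
$$\|u_m\|_4\leq\delta/2,\qquad a_m\leq t_m^{-10},\qquad b_{m,24}\leq t_m^5.$$
If these hold up to $m$, then \eqref{e-N1} and \eqref{e-N3} give
$\|h_m\|_1\leq Ca_m$ and $\|h_m\|_k\leq C_kb_{m,k}$. By \eqref{e-smooth},
\begin{equation}\label{e-step}
\|u_{m+1}-u_m\|_4\leq Ct_m^{-7},\qquad b_{m+1,k}\leq C_kt_m^2b_{m,k}.
\end{equation}
For large $t_0$ this gives the first and third claims at $m+1$. Taylor's formula
and \eqref{e-N2} give the second:
$$a_{m+1}\leq C\|h_m-\Pi_{t_m}h_m\|_3+C\|\Pi_{t_m}h_m\|_3^2
\leq Ct_m^{-21}b_{m,24}+Ct_m^4a_m^2\leq Ct_m^{-16}\leq t_{m+1}^{-10}.$$
For each fixed $k$, \eqref{e-step} shows that $b_{m,k}t_m^{-5}$ is eventually
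decreasing, so $\|u_{m+1}-u_m\|_k\leq C_k't_m^5$. Interpolating between the
orders $4$ and $2j-4$, we get $\|u_{m+1}-u_m\|_j\leq C_j''t_m^{-1}$ for
$j\geq4$. Thus $u_m$ converges in $C^\infty$, and its limit is a zero of $\Phi$.
\end{proof}

\section{The Radon transform of a chain of lenses}\label{s-chain}

Fix $N\geq2$ and smooth positive weights $w_i$ on $I^2$. The index $i$ runs over
$\mZ/N\mZ$.

\begin{definition}
A chain $\Lambda=(\Lambda_i)$ consists of lenses
$$\Lambda_i=\{(x,y)\in I^2:\ f_i(x)\leq y\leq g_i(x)\},$$
where $f_i,g_i\in\cD$ and $f_i<g_i$ on $(0,1)$. Put
$$X_i(x)=\int_{f_i(x)}^{g_i(x)}w_i(x,y)\,dy,\qquad
Y_i(y)=\int_{g_i^{-1}(y)}^{f_i^{-1}(y)}w_i(x,y)\,dx.$$
The Radon transform of the chain is $R[\Lambda]=(X_i-Y_{i-1})_i\in E^N$.
\end{definition}

For an $N$-tuple of continuous functions $\gamma=(\gamma_i)$ we have
$$\sum_i\int_IR[\Lambda]_i\,\gamma_i=\sum_i\iint_{\Lambda_i}S[\gamma]_i\,w_i,
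\qquad S[\gamma]_i(x,y)=\gamma_i(x)-\gamma_{i+1}(y).$$
So $S$ is the dual Radon transform. Its kernel consists of the tuples whose
entries all equal one constant, and $R[\Lambda]$ lies in the annihilator
$$G=\Big\{D\in E^N:\ \sum_i\int_ID_i=0\Big\}.$$

\begin{theorem}\label{t-chain}
Let $m_i\in\cD$ satisfy $m_{N-1}\circ\dots\circ m_0=\id$. Suppose that the
function
\begin{equation}\label{e-Q}
Q(y)=\frac{w_0(m_0^{-1}(y),y)}{w_1(y,m_1(y))\,m_1'(y)\,m_0'(m_0^{-1}(y))}
\end{equation}
is not constant on $I$. Then there are chains $\Lambda$ with $R[\Lambda]=0$ for
which all $f_i$ and $g_i$ are arbitrarily close to $m_i$ in $C^2$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{Thin lenses}

Choose a closed interval $Z\subset(0,1)$ on which $Q'\neq0$. Use $z=\pm Q$ as a
coordinate on $Z$, with the sign that makes it increasing, and write
$Z=\{|z-z_0|\leq3\lambda\}$. Choose $v_1\in E$, positive on $(0,1)$, such that
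$$v_1=1/z'\ \text{ on }Z,\qquad v_1(y)=y\ \text{ on }[0,\ell],\qquad
v_1(y)=1-y\ \text{ on }[1-\ell,1]$$
for some small $\ell>0$. Put $v_2=Qv_1$. Then
\begin{equation}\label{e-affine}
v_1\partial_y=\partial_z,\qquad v_2\partial_y=\pm z\partial_z\qquad\text{on }Z.
\end{equation}
Define
$$\mu_0=(v_1\circ m_0)\,w_0(\cdot,m_0),\qquad\mu_{i+1}=(m_i)_*\mu_i,\qquad
\sigma_i=\mu_i/w_i(\cdot,m_i).$$
This is consistent modulo $N$, since the composition of the $m_i$ is the
identity. Each $\sigma_i\in E$ is positive on $(0,1)$ and has simple zeros at
$0$ and $1$. By \eqref{e-Q},
\begin{equation}\label{e-fields}
\sigma_0\circ m_0^{-1}=v_1,\qquad\sigma_1/m_1'=v_2.
\end{equation}

For $u=(\xi_i,\eta_i)\in F=E^{2N}$ and $\eps>0$ put
$$f_i=m_i+\xi_i,\qquad s_i=\sigma_i+\eta_i,\qquad g_i=f_i+\eps s_i.$$
We work on the set $\cU=\{(\eps,u):0<\eps<\eps_0,\ \|u\|_4<\delta_0\}$. The
numbers $\eps_0,\delta_0$ will be decreased finitely many times, and \emph{all
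constants are uniform on $\cU$}. When $\eps_0,\delta_0$ are small, $f_i$ and
$g_i$ belong to $\cD$. Also $s_i>0$ on $(0,1)$, because the zeros of $\sigma_i$
are simple. So we have a chain $\Lambda$, and we set
$$\Phi_\eps(u)=\eps^{-1}R[\Lambda]\in G.$$
With $c_i^\tau=f_i+\tau\eps s_i$ and $e_i^\tau=s_i\,w_i(\cdot,c_i^\tau)$, the
substitutions $y=c_i^\tau(x)$ in $X_i$ and $x=(c_i^\tau)^{-1}(y)$ in $Y_i$ give
\begin{equation}\label{e-Phi}
\Phi_\eps(u)_i=\int_0^1\big(e_i^\tau-(c_{i-1}^\tau)_*e_{i-1}^\tau\big)\,d\tau.
\end{equation}
By \eqref{e-moser} and \eqref{e-push}, $\Phi_\eps$ satisfies \eqref{e-N1}. The
variation of $c_*e$ in the direction $(\dot c,\dot e)$ is
$c_*\dot e-(c_*(\dot ce))'$. Using this once and twice, we see that the $C^1$
norm of $\Phi_\eps'(u)h$ involves at most three derivatives of $u$ and two of
$h$, and that of $\Phi_\eps''(u)(h,h)$ at most four of $u$ and three of $h$. So
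\eqref{e-N2} holds. At $u=0$ and $\eps=0$ the right side of \eqref{e-Phi} is
$\mu_i-(m_{i-1})_*\mu_{i-1}=0$, and it depends smoothly on $\eps$. Therefore
\begin{equation}\label{e-small}
\|\Phi_\eps(0)\|_1\leq C\eps.
\end{equation}
It remains to find a right inverse of $\Phi_\eps'(u)$ satisfying \eqref{e-N3}.

\subsection{A contracting transfer operator}

Let $\Gamma\subset\cD$ be the group generated by the flows of $v_1$ and $v_2$.

\begin{lemma}\label{l-transfer}
There are finitely many $\gamma_j\in\Gamma$ and nonnegative
$\chi_j\in C^\infty(I)$ with $\sum_j\chi_j=1$ such that the operator
$\cL D=\sum_j(\gamma_j)_*(\chi_jD)$ has the following properties.
\begin{itemize}
\item[(i)] $\gamma_j'\geq2$ on $\supp\chi_j$.
\item[(ii)]
$\kappa:=\sup_I\sum_j(\chi_j/\gamma_j'^{\,2})\circ\gamma_j^{-1}\leq1/16$.
\item[(iii)] $\|\cL D\|_1\leq\|D\|_1/16$ whenever $D\in E$ and $\int_ID=0$.
\end{itemize}
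\end{lemma}

\begin{proof}
(a) We first work in the coordinate $z$. The $C^1$ norms of a density on $Z$ in
the coordinates $y$ and $z$ are equivalent. Let $Z'=\{|z-z_0|\leq\lambda\}$, let
$J$ be a large integer, and put $z_j=z_0+j\lambda/J$ for $|j|\leq J$. There are
$\vartheta_j\in\Gamma$ with
$$\vartheta_j(z)=z_0+J(z-z_j)\qquad\text{for }|z-z_j|\leq\lambda/J.$$
Indeed, by \eqref{e-affine} the flow of $v_1$ translates $z_j$ to $z_0$. For
small $t>0$, the dilation of $Z'$ about $z_0$ with ratio $e^t$ is $z\mapsto e^tz$
followed by a translation, and both are realized by the flows within $Z$. We
repeat this dilation until the total ratio is $J$. The image of
$\{|z-z_0|\leq\lambda/J\}$ stays in $Z'$ after each repetition.

Choose a smooth $b\geq0$, supported in $(-\lambda,\lambda)$, with
$\sum_{j\in\mZ}b(z-j\lambda)=1$. The functions $b_j(z)=b(J(z-z_j))$,
$|j|\leq J$, add up to $1$ on $Z'$. For a smooth density $H$ supported in $Z'$,
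$$\cL_0H(z):=\sum_j(\vartheta_j)_*(b_jH)(z)
=b(z-z_0)\cdot\frac1J\sum_jH\Big(z_j+\frac{z-z_0}J\Big).$$
Where $b(z-z_0)\neq0$, the second factor is a Riemann sum for
$\lambda^{-1}\int H$ with error $O(\|H\|_1/J)$. Its derivative is also
$O(\|H\|_1/J)$. Hence, with $C$ independent of $J$,
\begin{equation}\label{e-L0}
\|\cL_0H\|_1\leq C\Big|\int H\Big|+\frac CJ\|H\|_1.
\end{equation}

(b) We return to the coordinate $y$ and treat the ends of $I$. Let $\omega$ be
smooth on $[0,\infty)$, with $0\leq\omega\leq1$, equal to $1$ near $0$ and
supported in $[0,\ell)$. For $M\geq2$ put $\omega_-(y)=\omega(My)$ and
$\omega_+(y)=\omega(M(1-y))$. The map $\gamma_-=\exp((\log M)v_1)$ equals
$y\mapsto My$ on $\supp\omega_-$, so that
$$(\gamma_-)_*(\omega_-D)(y)=M^{-1}\omega(y)D(y/M).$$
The map $\gamma_+=\gamma_-^{-1}$ acts in the same way near $1$. Thus, with $C$
independent of $M$,
\begin{equation}\label{e-ends}
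\|(\gamma_\pm)_*(\omega_\pm D)\|_1+\Big|\int\omega_\pm D\Big|
\leq\frac CM\|D\|_1.
\end{equation}

(c) The flow of $v_1$ is transitive on $(0,1)$. So we can write
$1-\omega_--\omega_+$ as a finite sum of smooth functions $\omega_l\geq0$, with
$\zeta_l(\supp\omega_l)\subset Z'$ for suitable $\zeta_l\in\Gamma$. Set
$$H=\sum_l(\zeta_l)_*(\omega_lD),\qquad
\cL D=(\gamma_-)_*(\omega_-D)+(\gamma_+)_*(\omega_+D)+\cL_0H.$$
This has the required form. The maps are $\gamma_\pm$ and
$\vartheta_j\circ\zeta_l$, and the cutoffs are $\omega_\pm$ and
$\omega_l\cdot(b_j\circ\zeta_l)$. We have $\|H\|_1\leq C_M\|D\|_1$. If
$\int D=0$, then $\int H=-\int(\omega_-+\omega_+)D$, so \eqref{e-L0} and
\eqref{e-ends} give
$$\|\cL D\|_1\leq(C/M+C_M/J)\|D\|_1.$$
There are at most $C_MJ$ maps $\vartheta_j\circ\zeta_l$, and each has derivative
at least $J/C_M$ on the support of its cutoff. Hence
$\kappa\leq2/M^2+C_M^3/J$. Choose first $M$ and then $J$ large.
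\end{proof}

\subsection{Inversion of the linearized transform}

We call a family $T$ of linear operators, indexed by $(\eps,u)\in\cU$,
\emph{tame} if it satisfies the estimate \eqref{e-N3} for all $k\geq1$. For
$k=1$ the estimate says that $T$ is uniformly bounded in $C^1$. It follows that
sums and compositions of tame families are tame.

\begin{proposition}\label{p-inverse}
If $\eps_0$ and $\delta_0$ are small enough, then $\Phi_\eps'(u):F\to G$ has a
tame right inverse.
\end{proposition}

\begin{proof}
\emph{Step 1: the derivative.} For a variation $(\dot f_i,\dot s_i)$, with
$\dot g_i=\dot f_i+\eps\dot s_i$, define $a_i,b_i\in E$ by
$$a_i=w_i(\cdot,f_i)\dot f_i,\qquad a_i+\eps b_i=w_i(\cdot,g_i)\dot g_i.$$
Then $b_i=w_i(\cdot,g_i)\dot s_i+\dot f_is_i\int_0^1\partial_yw_i(\cdot,c_i^\tau)
\,d\tau$. So $(a,b)\mapsto(\dot f,\dot s)$ is a tame bijection of $F$, and we may
use $(a,b)$ as the unknown. The variations of $X_i$ and $Y_i$ are $\eps b_i$ and
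$(g_i)_*(a_i+\eps b_i)-(f_i)_*a_i$. Hence $\Phi_\eps'(u)$ becomes the operator
\begin{equation}\label{e-lin}
P(a,b)_i=b_i-(g_{i-1})_*b_{i-1}
-\eps^{-1}\big((g_{i-1})_*-(f_{i-1})_*\big)a_{i-1}.
\end{equation}
For $D\in E$, let $\iota D\in E^N$ have the entry $D$ at $i=1$ and zeros
elsewhere.

\emph{Step 2: transport along two flows.} Put
$$A_1=g_0\circ f_0^{-1}=\id+\eps V_1,\qquad
A_2=f_1^{-1}\circ g_1=\id+\eps V_2,$$
so that
$$V_1=s_0\circ f_0^{-1},\qquad
V_2=s_1\int_0^1(f_1^{-1})'\circ c_1^\tau\,d\tau.$$
For $\nu=1,2$ we have $\|V_\nu\|_k\leq C_k(1+\|u\|_{k+1})$. By \eqref{e-fields},
$V_\nu\to v_\nu$ uniformly as $\eps+\|u\|_4\to0$.

Fix $T>0$, let $0\leq m\leq T/\eps$, and put
$H_\nu=\sum_{j=0}^{m-1}(A_\nu^j)_*D$. By Lemma \ref{l-iter} and \eqref{e-push},
the maps $D\mapsto(A_\nu^{\pm m})_*D$ and $D\mapsto\eps H_\nu$ are tame. With all
unspecified entries of $a$ and $b$ equal to zero, \eqref{e-lin} gives
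\begin{align*}
P(a,b)&=\iota\big(D-(A_1^m)_*D\big)&&\text{for }a_0=\eps(f_0^{-1})_*H_1,\\
P(a,b)&=\iota\big(D-(A_2^m)_*D\big)&&\text{for }a_1=\eps(A_2)_*H_2,\quad
b_1=D-(A_2^m)_*D.
\end{align*}
In the second case $b_1=H_2-(A_2)_*H_2$, so the entry at $i=2$ equals
$(f_1)_*(A_2)_*H_2-(g_1)_*H_2=0$.

Write each $\gamma_j$ of Lemma \ref{l-transfer}, once and for all, as a product
of maps $\exp(tv_\nu)$. Let $\tilde\gamma_j$ be obtained by replacing each factor
with $A_\nu^{\lfloor t/\eps\rfloor}$. By Lemma \ref{l-iter},
\begin{equation}\label{e-words}
\|\tilde\gamma_j^{\pm1}\|_k\leq C_k(1+\|u\|_{k+1}),\qquad
\tilde\gamma_j\to\gamma_j\ \text{ in }C^2\ \text{ as }\ \eps+\|u\|_4\to0.
\end{equation}
We have the identities
$$1-(\gamma^{-1})_*=-(1-\gamma_*)(\gamma^{-1})_*,\qquad
1-\gamma_*\gamma'_*=(1-\gamma'_*)+(1-\gamma_*)\gamma'_*$$
for any two elements $\gamma,\gamma'$ of $\cD$. So the two formulas above yield
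tame families $T_j$ such that
\begin{equation}\label{e-lift}
PT_jD=\iota\big(D-(\tilde\gamma_j)_*D\big),\qquad D\in E.
\end{equation}

\emph{Step 3: contraction.} Let
$\tilde\cL D=\sum_j(\tilde\gamma_j)_*(\chi_jD)$. This operator preserves $E$ and
integrals. With $\beta_j=\tilde\gamma_j^{-1}$ and
$h_j=(\chi_j\circ\beta_j)\beta_j'\geq0$,
$$\tilde\cL D=\sum_jh_j\cdot D\circ\beta_j,\qquad
(\tilde\cL D)'=\sum_jh_j\beta_j'\cdot D'\circ\beta_j+\tilde\cL^\flat D,$$
where $\tilde\cL^\flat D=\sum_jh_j'\cdot D\circ\beta_j$. Define $\cL^\flat$ from
$\cL$ in the same way. By \eqref{e-words}, as $\eps+\|u\|_4\to0$,
$$\tilde\kappa:=\sup_I\sum_jh_j\beta_j'\to\kappa,\qquad
\|\tilde\cL D-\cL D\|_0+\|\tilde\cL^\flat D-\cL^\flat D\|_0\leq o(1)\|D\|_1.$$
If $\int D=0$, then
$\|\cL^\flat D\|_0\leq\|\cL D\|_1+\kappa\|D\|_1\leq\|D\|_1/8$. After decreasing
$\eps_0$ and $\delta_0$, we therefore have $\tilde\kappa\leq1/4$,
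$\beta_j'\leq1$ on $\supp h_j$, and
\begin{equation}\label{e-C1}
\|\tilde\cL D\|_1\leq\tfrac12\|D\|_1\qquad\text{for }D\in E\text{ with }\int D=0.
\end{equation}

Let $k\geq2$. In $(\tilde\cL D)^{(k)}$, the terms containing $D^{(k)}$ are
bounded by $\sup\sum_jh_j(\beta_j')^k\|D\|_k\leq\tilde\kappa\|D\|_k$. By
\eqref{e-moser} and \eqref{e-words}, the coefficient of $D^{(l)}\circ\beta_j$,
$l<k$, is bounded by $C_k(1+\|u\|_{k-l+2})$. Using \eqref{e-interp} and the
bound on $\|u\|_3$, and treating the lower derivatives of $\tilde\cL D$ alike,
we obtain
\begin{align*}
\|\tilde\cL D\|_k&\leq\tfrac14\|D\|_k
+C_k\big(\|D\|_{k-1}+(1+\|u\|_{k+2})\|D\|_0\big)\\
&\leq\tfrac12\|D\|_k+C_k'(1+\|u\|_{k+2})\|D\|_1,
\end{align*}
the last line by interpolation. Together with \eqref{e-C1}, this gives
$$\sum_{m\geq0}\|\tilde\cL^mD\|_k\leq2\|D\|_k+4C_k'(1+\|u\|_{k+2})\|D\|_1$$
when $\int D=0$. So $1-\tilde\cL$ has a tame inverse on the elements of $E$ with
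integral zero.

\emph{Step 4: the right inverse.} Let $D\in G$. Put $b_1=0$ and
$b_i=D_i+(g_{i-1})_*b_{i-1}$ for $i=2,\dots,N$. By \eqref{e-lin},
$D-P(0,b)=\iota H$ for some $H\in E$. Both $b$ and $H$ depend tamely on $D$, and
$\int H=0$ because $D$ and $P(0,b)$ lie in $G$. Let
$\tilde H=(1-\tilde\cL)^{-1}H$. By \eqref{e-lift},
$$\iota H=\sum_j\iota\big(\chi_j\tilde H-(\tilde\gamma_j)_*(\chi_j\tilde H)\big)
=P\sum_jT_j(\chi_j\tilde H).$$
Thus $D\mapsto(0,b)+\sum_jT_j(\chi_j\tilde H)$ is a tame right inverse of $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-chain}]
Let $0<\delta\leq\min(1,\delta_0)$. The maps $\Phi_\eps$ satisfy
\eqref{e-N1}--\eqref{e-N3} with constants independent of $\eps$. By
\eqref{e-small} and Lemma \ref{l-NM}, for all small $\eps>0$ there is $u$ with
$\|u\|_4<\delta$ and $\Phi_\eps(u)=0$. The corresponding chain has
$R[\Lambda]=0$, and $f_i,g_i$ are within $\delta+C\eps$ of $m_i$ in $C^2$.
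\end{proof}

\section{Hyperplanes tangent to a ball}\label{s-A}

Let $e(t)=(\cos t,\sin t)$, and let $\ell_t=\{z\in\mR^2:(z,e(t))=1\}$ be a
tangent line of the unit disc. A point outside the disc lies on two such lines,
$\ell_\varphi$ and $\ell_\psi$ with $\varphi<\psi<\varphi+\pi$, and equals
$$z(\varphi,\psi)=\frac{e(\theta)}{\cos\alpha},\qquad
\theta=\frac{\varphi+\psi}2,\quad\alpha=\frac{\psi-\varphi}2.$$
The line $\ell_t$ consists of the point $e(t)$ and the half-lines $\varphi=t$ and
$\psi=t$, on which the distance from $e(t)$ is $\tan\alpha$. The area element is
$\frac12\sec^2\alpha\tan\alpha\,d\varphi\,d\psi$. Finally, $(z,e(t))>1$ if and
only if $t\in(\varphi,\psi)$ modulo $2\pi$.

The next lemma reduces the Radon transform in $\mR^4$ to a planar slice.

\begin{lemma}\label{l-slice}
Let $F(\xi,\rho)$ be a bounded measurable function on $\mR^2$, with compact
support and even in $\rho$. Put $\tilde F(\xi,y)=F(\xi,|y|)$ on $\mR\times\mR^3$.
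If $0<t<\pi$, $\omega\in S^2$ and
$H=\{(\xi,y):\xi\cos t+(y,\omega)\sin t=1\}$, then
$$R[\tilde F](H)=\frac{2\pi}{\sin t}
\iint_{\xi\cos t+\rho\sin t>1}\rho\,F(\xi,\rho)\,d\xi\,d\rho.$$
\end{lemma}

\begin{proof}
On $H$ we have $(y,\omega)=p(\xi):=(1-\xi\cos t)/\sin t$. The volume element is
$d\xi\,dy'/\sin t$, where $y'\in\omega^\perp\cong\mR^2$. Polar coordinates in
$y'$ give
$$\int F\Big(\xi,\sqrt{p^2+|y'|^2}\Big)\,dy'
=2\pi\int_{|p|}^\infty\rho F(\xi,\rho)\,d\rho
=2\pi\int_p^\infty\rho F(\xi,\rho)\,d\rho,$$
since $\rho F$ is odd in $\rho$. Now integrate in $\xi$.
\end{proof}

\begin{thmA}
Let $n=2$ or $n=4$, and let $r>1$. Arbitrarily close to $r\mB$ in the Hausdorff
metric there are convex bodies $K\neq L$ in $\mR^n$, containing $\mB$ in their
interiors, whose sections by each hyperplane tangent to $\mB$ have equal
volumes. For $n=2$ they can be chosen origin-symmetric.
\end{thmA}

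\begin{proof}
Let $q$ be a large power of $2$ and put $\Delta=2\pi/q$. Choose an odd $p$ such
that $\beta=p\Delta\in(0,\pi)$ and $r_0=\sec(\beta/2)$ is close to $r$. For
$x,y\in I$ set
$$\tau_i(x)=\Big(i-\frac12\Big)\beta+\frac\Delta8(1+x),\qquad
z_i(x,y)=z\big(\tau_i(x),\tau_{i+1}(y)\big).$$
The maps $z_i$ depend only on $i$ modulo $q$, and the $q$ intervals $\tau_i(I)$
are disjoint modulo $2\pi$. At $z_i(x,y)$ we have
\begin{equation}\label{e-angles}
\theta=i\beta+\frac\Delta{16}(2+x+y),\qquad
\alpha=\frac\beta2+\frac\Delta{16}(y-x)\in\Big(0,\frac\pi2\Big).
\end{equation}
The image of the diagonal $y=x$ is the arc $\mathcal A_i$ of the circle of radius
$r_0$ on which $\theta\in i\beta+[\Delta/8,\Delta/4]$. These $q$ arcs and their
mirror images in the first coordinate axis are pairwise disjoint, and none of
them meets that axis.

Take either the $q$ arcs or all $2q$ arcs, and join consecutive ones by chords.
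This gives a convex curve, with an interior angle less than $\pi$ at every
junction. If $c\in\cD$ is $C^2$-close to the identity, the image under $z_i$ of
the graph of $c$ is an arc which is $C^2$-close to $\mathcal A_i$ and has the
same ends. Replacing the arcs by such images preserves their positive curvature
and the angle condition. So the new curve bounds a convex body. For large $q$,
this body is close to the disc of radius $r$ and contains the unit disc in its
interior. By \eqref{e-angles}, the upper graph of a lens gives the outer arc.

\medskip\noindent
(i) Let $n=2$. Take $N=2$ and $w_0=w_1=w=\frac12\sec^2\alpha$, with $\alpha$ as
in \eqref{e-angles}. Let $m_0=h$ and $m_1=h^{-1}$, where $h\in\cD$ is $C^2$-close
to the identity but different from it. Then
$$Q(y)=\frac{w(h^{-1}(y),y)}{w(y,h^{-1}(y))}$$
equals $1$ exactly at the fixed points of $h$, so it is not constant. Take a
chain from Theorem \ref{t-chain} and extend it $2$-periodically to
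$i\in\mZ/q\mZ$. Let $K$ be formed with the graphs of $g_i$ for even $i$ and of
$f_i$ for odd $i$. Let $L$ be formed with the opposite choices. Away from the
boundary arcs,
$$\one_K-\one_L=\sum_i(-1)^i\one_{z_i(\Lambda_i)},$$
and each $\ell_t$ meets these arcs in at most two points of each boundary. If
$t$ lies in none of the intervals $\tau_i(I)$, then $\ell_t$ misses all the
lenses. If $t=\tau_i(x)$, then the half-line $\varphi=t$ meets only
$z_i(\Lambda_i)$ and the half-line $\psi=t$ meets only
$z_{i-1}(\Lambda_{i-1})$. Since $\partial_\psi\tan\alpha=-\partial_\varphi
\tan\alpha=w$, we get
$$R[\one_K-\one_L](\ell_t)=(-1)^i\frac\Delta8\big(X_i(x)-Y_{i-1}(x)\big)=0.$$
The lenses have interior points, so $K\neq L$. Both bodies are invariant under
the rotation by $2\beta$, hence under the rotation by $(q/4)2\beta=p\pi$. So they
are origin-symmetric.

\medskip\noindent
(ii) Let $n=4$, and write points of the plane as $(\xi,\rho)$. Take $N=q$,
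$m_i=\id$ and
$$w_i=\tfrac12|\sin\theta|\sec^3\alpha\tan\alpha,$$
with $\theta,\alpha$ as in \eqref{e-angles}. These weights are smooth and
positive, and $w_i\,d\varphi\,d\psi=|\rho|\,d\xi\,d\rho$. With
$\theta=\Delta(1+y)/8$ we have $1/Q(y)=|\cos\beta+\sin\beta\cot\theta|$, which
is not constant. Take a chain from Theorem \ref{t-chain}.

Define planar convex bodies $K_0,L_0$, symmetric in the $\xi$-axis, using all
$2q$ arcs. For $K_0$, replace $\mathcal A_i$ by the image of the graph of $g_i$
if $\mathcal A_i$ lies in $\{\rho>0\}$, and by that of $f_i$ otherwise. Replace
the mirror arcs by the mirror images. For $L_0$ make the opposite choices. Then
$K_0\neq L_0$, and $F=\one_{K_0}-\one_{L_0}$ satisfies, almost everywhere,
$$\rho F(\xi,\rho)=W(\xi,\rho)-W(\xi,-\rho),\qquad
W=|\rho|\sum_i\one_{z_i(\Lambda_i)}.$$
Let $C(t)$ be the integral of $W$ over the half-plane $(z,e(t))>1$, that is, over
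the points with $t\in(\varphi,\psi)$. The derivative of $C$ is the
$\varphi$-marginal of the measure $W\,d\xi\,d\rho$ minus its $\psi$-marginal. It
vanishes outside the intervals $\tau_i(I)$, and
$$C'(\tau_i(x))=\frac\Delta8\big(X_i(x)-Y_{i-1}(x)\big)=0.$$
So $C$ is constant.

Let $K=\{(\xi,y)\in\mR\times\mR^3:(\xi,|y|)\in K_0\}$, and define $L$ likewise.
These are different convex bodies, close to $r\mB$ and containing $\mB$ in their
interiors. By Lemma \ref{l-slice}, for $0<t<\pi$,
$$R[\one_K-\one_L](H)=\frac{2\pi}{\sin t}\big(C(t)-C(-t)\big)=0.$$
The two remaining tangent hyperplanes, $t=0$ and $t=\pi$, are covered by
continuity, since they meet the interiors of $K$ and $L$.
\end{proof}

\section{Lines through two points}\label{s-B}

An invertible affine map multiplies all lengths on a given line by one factor,
so it preserves equality of directed X-rays. We may therefore place the sources
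where we like. In the $(\xi,\eta)$-plane, let $p_1=(-1,0)$ and $p_2=(1,0)$.
Consider the projective map
$$\Theta(s,t)=\frac{(s-t,\ 2)}{4+s+t}$$
from $\{s+t>-4\}$ onto $\{\eta>0\}$. It preserves convexity. We have
$\xi+1=(2+s)\eta$ and $1-\xi=(2+t)\eta$. So the lines $s=\mathrm{const}$ are sent
to rays from $p_1$, and the lines $t=\mathrm{const}$ to rays from $p_2$. The
length elements on these rays are
$$2\sqrt{1+(2+s)^2}\;W\,dt\quad\text{and}\quad2\sqrt{1+(2+t)^2}\;W\,ds,
\qquad W(s,t)=(4+s+t)^{-2}.$$
Thus, for convex bodies $K_0,L_0\subset[-1,1]^2$, the bodies $\Theta(K_0)$ and
$\Theta(L_0)$ have equal directed X-rays at $p_1$ and $p_2$ if and only if
\begin{equation}\label{e-two}
R[W(\one_{K_0}-\one_{L_0})]=0\quad
\text{on all horizontal and vertical lines.}
\end{equation}

\begin{thmB}
Let $n\geq2$ and let $p_1,p_2$ be distinct points of $\mR^n$. There are convex
bodies $K\neq L$ in $\mR^n$, disjoint from the line through $p_1$ and $p_2$,
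which have equal directed X-rays at $p_1$ and at $p_2$.
\end{thmB}

\begin{proof}
Let $n=2$ first. Parametrize the four quadrants of $[-1,1]^2$ by $I^2$:
\begin{align*}
k_0(x,y)&=(1-x,\,y),&k_1(x,y)&=(y-1,\,x),\\
k_2(x,y)&=(x-1,\,-y),&k_3(x,y)&=(1-y,\,-x).
\end{align*}
Take $N=4$ and $w_i=W\circ k_i$. Choose $h\in\cD$ with $h''>0$, and put
$m_0=m_2=h^{-1}$ and $m_1=m_3=h$. Then
$$Q(y)=\frac{W(1-h(y),\,y)}{W(h(y)-1,\,y)}$$
equals $1$ only at $y=1$. Theorem \ref{t-chain} gives a chain with
$R[\Lambda]=0$ in which $f_i,g_i$ are concave for even $i$ and convex for odd
$i$.

The images under $k_i$ of the graphs of $g_i$ are four monotone arcs joining
$(1,0)$, $(0,1)$, $(-1,0)$, $(0,-1)$ in turn. The upper two form the graph of a
concave function and the lower two the graph of a convex function. So they bound
a convex body $K_0$. Define $L_0$ in the same way from the $f_i$. Then
$K_0\neq L_0$ and, away from the arcs,
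$$\one_{K_0}-\one_{L_0}=\sum_i(-1)^i\one_{k_i(\Lambda_i)}.$$
For $0<x\leq1$, the transform in \eqref{e-two} on the lines $t=x$ and $t=-x$
equals $Y_0(x)-X_1(x)$ and $Y_2(x)-X_3(x)$. For $0\leq x<1$, on the lines
$s=1-x$ and $s=x-1$ it equals $X_0(x)-Y_3(x)$ and $X_2(x)-Y_1(x)$. All of these
vanish. On the two axes, $K_0$ and $L_0$ have the same chords. So \eqref{e-two}
holds, and $K=\Theta(K_0)$, $L=\Theta(L_0)$ are as required.

For $n\geq3$, identify $\mR^2$ with $\mR^2\times\{0\}\subset\mR^n$ and put
$$\hat K=\{(\xi,\eta,\zeta)\in\mR^2\times\mR^{n-2}:\ (\xi,\eta)\in K,\
|\zeta|\leq\eta\}.$$
Define $\hat L$ likewise. These are different convex bodies in $\{\eta>0\}$. A
ray from $p_1$ or $p_2$ which meets one of them lies in a plane
$\{\zeta=\eta c\}$ with $|c|\leq1$. The projection of this plane onto $\mR^2$ is
an affine bijection. It fixes $p_1$ and $p_2$ and maps the sections of $\hat K$
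and $\hat L$ onto $K$ and $L$. Hence $\hat K$ and $\hat L$ have equal directed
X-rays at both points.
\end{proof}

\end{document}
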